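\documentclass{article}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}

\title{Sharp Elekes--R\'onyai bounds for split polynomials\\ and distinct volumes on the moment curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Jahn and Raz proved that a real polynomial of rank $r\ge2$ takes $\Omega(n^{5/2-2/r-\eps})$ values on every $n\times\cdots\times n$ grid. They deduced the same bound, with $r=d$, for the number of distinct volumes of simplices spanned by $n$ points on the moment curve in $\RR^d$.

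We show that the number of distinct volumes is $\Omega(n^{d-\eps})$, which is optimal up to $\eps$ in every dimension. This follows from a general theorem: for nonzero integers $m_j$ and an \emph{arbitrary} nowhere-zero function $W$, the function
$$
W(x_1,\ldots,x_k)\prod_{j=1}^k(x_0-x_j)^{m_j}
$$
takes $\Omega(n^{k-\eps})$ values on every $n\times\cdots\times n$ grid in $\CC^{k+1}$. For polynomials of this form, the exponent is thus as large as the rank. We also determine the Elekes--R\'onyai exponent of every product of differences of variables.
\end{abstract}

\section{Introduction}

Many Erd\H{o}s-type problems ask how few values an algebraic function can take on a grid. Given a polynomial $f$ and sets $A_1,\ldots,A_k$ of size $n$, one wants a lower bound on the size of the image $f(A_1,\ldots,A_k)$. Elekes and R\'onyai~\cite{ER} showed that for $k=2$ the image is superlinear, unless $f$ is a disguised sum or product. The bound was made $\Omega(n^{4/3})$ in~\cite{RSS} and $\Omega(n^{3/2})$ in~\cite{SZ}. For $k\ge3$, the exponent $3/2$ was obtained in~\cite{RSZ,RS}.

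To gain from additional variables, Jahn and Raz~\cite{JR} introduced the \emph{rank} of $f$. One expands $f$ in powers of one variable, takes the generic rank of the Jacobian matrix of the coefficients, and maximizes over the choice of the variable.

\begin{thm}[{\bf Jahn--Raz~\cite{JR}}]\label{thm:JR}
A real polynomial of rank $r\ge2$ takes $\Omega(n^{5/2-2/r-\eps})$ values on every $n\times\cdots\times n$ real grid. In particular, $n$ points on the moment curve $(t,t^2,\ldots,t^d)$ span simplices of $\Omega(n^{5/2-2/d-\eps})$ distinct $d$-volumes.
\end{thm}

These exponents stay below $5/2$, whereas an arithmetic progression suggests the exponent $d$ for volumes. Large exponents are known for some specially designed polynomials; see Garaev and Konyagin~\cite{GK}. On the other hand, the recent counterexamples to the sum-product conjecture~\cite{BSSZ} and to Elekes' conjecture on expanding polynomials~\cite{Poh} show that the integers need not predict the true exponent. Moreover, no theorem that uses only the rank can approach the exponent $d$.

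\begin{exmp}
The polynomial $f=y_0+y_1x+\cdots+y_{r-1}x^{r-1}$ has rank $r$, for $r\ge2$. Put $e=\lceil\sqrt{r+1}\rceil-1$. A positive proportion of the integer polynomials of degree $e$ are primitive, irreducible, and have a real root. So we can let $x$ range over $n$ real roots of such polynomials with coefficients $O(H)$, where $H=n^{1/(e+1)}$. Let each $y_i$ range over $\{1,\ldots,n\}$. Fix $x$. Adding multiples of its minimal polynomial to $(y_i)$ shows that every value is attained $\Omega((n/H)^{r-e})$ times in an integer box of side $O(n)$. Hence the whole image has size $O(n\cdot n^eH^{r-e})=O(n^{2\sqrt{r+1}})$.
\end{exmp}

\paragraph{Our results.}
We show that the exponent does reach the rank when $f$, as a polynomial in one variable, has the other variables as its roots. No assumption at all is needed on the leading coefficient.

\begin{thm}\label{mainthm}
Fix $\eps>0$ and integers $m_1,\ldots,m_k$, and put $J=\{j\mid m_j\ne0\}$. Let $X,A_1,\ldots,A_k\subset\CC$ be sets of size $n$, let $W:A_1\times\cdots\times A_k\to\CC\setminus\{0\}$ be any function, and put
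$$
f(x,\ba)=W(\ba)\prod_{j\in J}(x-a_j)^{m_j},\qquad \ba=(a_1,\ldots,a_k).
$$
One can delete $o(n^{k+1})$ points from $X\times A_1\times\cdots\times A_k$ so that, for all $x$ and $y$, the remaining solutions $\ba$ of $f(x,\ba)=y$ have at most $n^\eps$ distinct projections $(a_j)_{j\in J}$. In particular,
$$
|f(X,A_1,\ldots,A_k)|=\Omega\left(n^{|J|-\eps}\right).
$$
The bounds depend only on $\eps$, $k$ and the $m_j$.
\end{thm}

If $W$ is a nonzero polynomial and all the $m_j$ are positive, then $f$ has rank $k$ and takes $\Omega(n^{k-\eps})$ values; the zeros of $W$ form a negligible part of the grid. Taking $J=\{1\}$ and $W=a_2$, so that $x,y,a_1$ determine $a_2$, gives the sharp exponent in $|A(B+C)|=\Omega(n^{2-\eps})$ for any three $n$-element sets; compare~\cite{MRS}.

Iterating the theorem settles the problem for all products of differences.

\begin{thm}\label{thm:graph}
Let $G$ be a graph on $\{1,\ldots,k\}$ with $c$ connected components, and let $m_{ij}$ be nonzero integers. Let $A_1,\ldots,A_k\subset\CC$ have size $n$, let $g_i:A_i\to\CC\setminus\{0\}$ be arbitrary, and put
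$$
f=\prod_{i=1}^k g_i(x_i)\prod_{ij\in E(G),\ i<j}(x_i-x_j)^{m_{ij}}.
$$
Then, for every $\eps>0$, one can delete $o(n^k)$ points of the grid so that $f$ takes no value more than $n^{c+\eps}$ times. In particular, $|f(A_1,\ldots,A_k)|=\Omega(n^{k-c-\eps})$.
\end{thm}

The exponent is optimal for every graph and all $m_{ij}$: if $g_i=1$ and $A_i=\{1,\ldots,n\}$, translation invariance leaves $O(n^{k-c})$ values. For earlier work on matchings and on the $4$-cycle, with equal sets, see~\cite{BRZ,HRS,Rud}. The complete graph gives our main application.

\begin{thm}\label{thm:app}
For every $d\ge2$ and $\eps>0$, any $n$ points on the moment curve in $\RR^d$ span simplices of
$$\Omega\left(n^{d-\eps}\right)$$
distinct $d$-volumes, and some $n$ points span $O(n^d)$. The lower bound holds on every projective image of the moment curve. In particular, $n$ points on a nondegenerate conic span $\Omega(n^{2-\eps})$ distinct triangle areas.
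\end{thm}

Our results do not cover general polynomials of rank $r$, nor general curves.

For integers of polynomial size, Theorem~\ref{mainthm} resembles the divisor bound, since $x-a_j$ divides $f$ when the $m_j$ are positive. The proof builds a substitute for that bound which is uniform over all number fields and all heights. The use of heights and the product formula for a problem of this type is modelled on OpenAI's proof of the weak pinned distance theorem~\cite{OAI}. The positivity we exploit is that of Gallagher's larger sieve~\cite{Gal} and of the energy proof of equidistribution of small points~\cite{FRL}. We also borrow entropy increments of random walks~\cite{KV}, conditioning on random samples~\cite{RT}, weak regularity~\cite{FK}, and Beck's argument~\cite{Beck}. The main new steps are the removal of $W$, and Lemma~\ref{lem:sparse}, which extracts the rare prime factors of one term from a product.

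\paragraph{Organization of the paper.}
Section~\ref{sec:pre} collects the standard tools, and Section~\ref{sec:lemmas} proves two lemmas. Section~\ref{sec:special} treats two special configurations of heights, from which Theorem~\ref{mainthm} is deduced in Section~\ref{sec:main}. Theorems~\ref{thm:graph} and~\ref{thm:app} are proved in Section~\ref{sec:app}.

\section{Incidences and heights}\label{sec:pre}

We use the complex Szemer\'edi--Trotter theorem. By generic projection it holds in every dimension.

\begin{thm}[{\bf T\'oth~\cite{Toth}, Zahl~\cite{Zahl}}]\label{thm:ST}
For $t\ge2$, the number of lines containing at least $t$ of $n$ given points of a complex projective space is $O(n^2/t^3+n/t)$.
\end{thm}

For heights we refer to~\cite[Chapter 1]{BG}. Let $F$ be a number field. For each place $v$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value, and put $w_v=[F_v:\mathbb Q_v]/[F:\mathbb Q]$. For a real function $Y$ of the place, write
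$$
\textstyle\int Y=\sum_v w_vY_v,\qquad \|Y\|=\int|Y|,\qquad Y^+=\max(Y,0).
$$
The indicator $\one_\infty$ of the archimedean places has norm $1$. For $z\ne0$ put $\ell_v(z)=-\log|z|_v$. Then $\int\ell(z)=0$ and $\|\ell(z)\|=2\hgt(z)$, where $\hgt$ is the absolute logarithmic height. A fixed rational expression in numbers of height at most $g$, with $g\ge1$, has height $O(g)$.

For a finite set $A$ of algebraic numbers, let $\mathfrak h(A)$ be the least integer $h\ge1$ such that some M\"obius map over $\overline{\mathbb Q}$ sends $A$ to finite numbers of height at most $h$.

Put $\lambda_v(y)=\log\max(1,|y|_v)$ at finite places and $\lambda_v(y)=\frac12\log(1+|y|_v^2)$ at archimedean places. Then $\hgt(y)\le\|\lambda(y)\|\le\hgt(y)+1$. For $y\ne z$ define
$$
\delta(y,z)=\ell(y-z)+\lambda(y)+\lambda(z).
$$
The number $e^{-\delta_v(y,z)}\le1$ is the chordal distance at $v$. So for distinct $y,y',y''$ we have
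\begin{equation}\label{eq:delta}
\|\delta(y,y')\|=\|\lambda(y)\|+\|\lambda(y')\|,\qquad
\delta(y',y'')\ge\min\big(\delta(y,y'),\delta(y,y'')\big)-\one_\infty .
\end{equation}
For $T>0$ define the truncation
$$
K_{v,T}(y,z)=\begin{cases}\min(\delta_v(y,z),T)&v\text{ finite},\\
-\frac12\log\left(1-(1-e^{-2T})(1-e^{-2\delta_v(y,z)})\right)&v\text{ archimedean},\end{cases}
$$
with $K_{v,T}(y,y)=T$. For the untruncated function we adopt the convention $\delta(y,y)=0$.

\begin{lem}\label{lem:kernel}
(i) The kernel $K_{v,T}$ is positive semidefinite, with values in $[0,T]$. At an archimedean place, off the diagonal, $0\le\min(\delta_v,T)-K_{v,T}\le\frac12e^{-2|\delta_v-T|}$.

(ii) Let $p\ge1$ be an integer and $T'\ge2T$, with $T\ge1$ if $v$ is archimedean. Then $C_pT^{p-1}K_{v,T'}-(K_{v,T})^p$ is positive semidefinite, for a constant $C_p$. The power is taken pointwise.
\end{lem}

\begin{proof}
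At a finite place, ``$y=z$ or $\delta_v(y,z)\ge t$'' is an equivalence relation, so its indicator $E_t$ is positive semidefinite. Both parts follow from $(K_{v,T})^p=\int_0^Tpt^{p-1}E_t\,dt$.

At an archimedean place, $e^{-2K_{v,T}}$ lies between the maximum and the sum of $e^{-2\delta_v}$ and $e^{-2T}$. This gives the estimate in (i). The kernel
$$Q(y,z)=\frac{|1+y\bar z|^2}{(1+|y|^2)(1+|z|^2)}$$
and its powers are positive semidefinite, and $K_{v,T}=\sum_{j\ge1}q^jQ^j/(2j)$, where $q=1-e^{-2T}$. Differentiation shows that the coefficient of $t^j$ in $(-\log(1-t))^p$ is at most $p(1+\log j)^{p-1}/j$. With $q'=1-e^{-2T'}$ we have $q/q'\le\exp(-e^{-2T}/2)$. Hence $(1+\log j)^{p-1}(q/q')^j=O_p(T^{p-1})$, and (ii) follows by comparing coefficients.
\end{proof}

We write $H$ and $I$ for Shannon entropy and mutual information. For a random variable $a$, the expression $\PP(a\mid\cF)$ denotes the conditional probability of the value that actually occurs. To \emph{clip} a function at $U$ means to replace it, at each place, by the nearest point of $[-U_v,U_v]$.

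\section{Two lemmas}\label{sec:lemmas}

In the first lemma we observe the sum of a signal and a noise that is rarely large at any given place. The lemma says that a little side information suffices to recover the large values of the signal.

\begin{lem}\label{lem:sparse}
Let $K\ge1$ and $\eps,\eta\in(0,1)$, and put $\sigma=\eps\eta/(20K)$. For every $C$ there is $r\ge1$ such that the following holds for large $n$.

Fix a finite set of places with arbitrary positive weights $w_v$, and a positive function $s$ on it. Let $\xi,\omega$ be random variables with finitely many values, where $\xi$ has at most $n^K$ values. Let $\phi=\phi(\xi)$, $Y=Y(\omega)$ and $N$ be random functions of the place. Assume that $\|s\|,\|\phi\|,\|Y\|\le C$, and that
$$
\EE\|Y-\phi-N\|\le\sigma,\qquad \PP(|N_v|>Ts_v\mid\xi)\le C(T^{-1/2}+1/n)\quad\text{for all $v$ and $T\ge1$}.
$$
Then there are a finite-valued variable $Z$, conditionally independent of all previous variables given $\xi$, and a function $\hat\phi=\hat\phi(\omega,Z)$ with $|\hat\phi|\le|Y|$, such that
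$$
I(\xi;Z\mid\omega)\le\eta\log n,\qquad \EE\big\|(|\phi-\hat\phi|-rs)^+\big\|\le\eps .
$$
\end{lem}

\begin{proof}
For a large constant $T_0$, the function $Y^*=|Y|+T_0s$ satisfies
$$
\EE\|(|\phi|-Y^*)^+\|\le\sigma+\EE\textstyle\int|\phi|\one_{|N|>T_0s}\le2\sigma .
$$
We construct a sequence of pairs $(Z,U)$. Each $Z$ is conditionally independent of the previous variables given $\xi$, and each $U=U(Z)\ge0$ has bounded norm. Call $\EE\|(|\phi|-U)^+\|$ the \emph{loss}. We start with $Z=\xi$ and $U=|\phi|$, and stop as soon as $I(\xi;Z\mid\omega)\le\eta\log n$.

Suppose we have not stopped. Put $\Theta=(\xi,\omega,Z)$ and $G=\min(|\phi|,Y^*,U)$. Let $M$ be a constant with $\|Y^*\|,\|U\|\le M/2$. Given $\Theta$, draw independent samples $v_1,v_2,\ldots$ from the law $P_\Theta$ that gives mass $w_vG_v/M$ to $v$, and the remaining mass to a dummy symbol. Write $\mathbf v_j=(v_1,\ldots,v_j)$.

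The law defined in the same way from $Y^*$ depends only on $\omega$, and it is at least $P_\Theta/2$. Hence $I(\Theta;\mathbf v_j\mid\omega)\le j\log2$. Using $U$ instead, $I(\Theta;\mathbf v_j\mid Z)\le j\log2$. Therefore
\begin{equation}\label{eq:common}
I(\Theta;\mathbf v_j)\le I(Z;\omega)+I(Z;\mathbf v_j\mid\omega)+I(\Theta;\mathbf v_j\mid Z)\le I(Z;\omega)+2j\log2 .
\end{equation}
Apply this with $j_0=\lfloor\frac\eta3\log n\rfloor$, and note that $I(Z;\omega)\le K\log n$. By the chain rule, some $j<j_0$ satisfies $I(\Theta;v_{j+1}\mid\mathbf v_j)\le6K/\eta$.

This information is $\EE\sum P_\Theta\log(P_\Theta/\bar P)$, where $\bar P$ is the law defined from $\bar G=\EE[G\mid\mathbf v_j]$. The negative terms of the sum add up to at least $-1$. So, for a large constant $b$,
$$
\EE\big\|G\one_{G>b\bar G}\big\|\le\frac{M(6K/\eta+1)}{\log b}\le\sigma .
$$
Draw the new variable $Z'$ afresh from the conditional law of $\mathbf v_j$ given $\xi$, and put $U'=b\bar G(Z')$. Then $\|U'\|\le bC$, and the loss grows by at most $3\sigma$. Since $I(Z;\omega)=I(\xi;Z)-I(\xi;Z\mid\omega)$, inequality \eqref{eq:common} gives
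$$
I(\xi;Z')\le I(\xi;Z)-\tfrac\eta2\log n .
$$
Thus the process stops within $2K/\eta$ steps, with loss at most $0.3\eps$, and with $\|U\|$ bounded in terms of $K,\eps,\eta,C$.

Let $\hat\phi$ be $Y$ clipped at $U$. Then
$$
|\phi-\hat\phi|\le(|\phi|-U)^++|Y-\phi-N|+rs+2U\one_{|N|>rs}.
$$
As $U$ and $N$ are independent given $\xi$, the last term has expected norm at most $\eps/2$ for large $r$ and $n$.
\end{proof}

The second lemma is a version of Beck's theorem, in which numbers of small height play the role of scalars.

\begin{lem}\label{lem:beck}
Fix $\beta,\tau>0$, and let $n$ be large and $g\ge1$. Let $X,A\subset F$ have size $n$. For $y\in X\cup A$ let $u_y$ be a function of the place, and put $\Gamma(y,z)=\ell(y-z)+u_y+u_z$. Let $\pi$ be a measure of mass at least $\tau$ on triples $(x,a,a')\in X\times A\times A$ of distinct numbers, symmetric in $a,a'$, with
$$
\textstyle\sum_{a'}\pi(x,a,a')\le n^{-2},\qquad\pi(x,a,a')\le n^{-2-\beta}.
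$$
Assume that, for each triple in the support, $\Gamma(x,a)$, $\Gamma(x,a')$ and $\Gamma(a,a')$ are within distance $g$ of one another. Then there are $X'\subset X$ and $A'\subset A$, of size $\Omega(n)$, with $\mathfrak h(X'\cup A')=O(g)$. The constants depend only on $\beta,\tau$.
\end{lem}

\begin{proof}
Call a number \emph{small} if its height is $O(g)$. The constant here will be enlarged a bounded number of times.

Join $x$ to $a$ if they begin a triple in the support. A point $x$ of mass $\pi(x)$ has at least $n^2\pi(x)$ neighbors. By Cauchy--Schwarz, the neighbors of some $a^*$ have total mass at least $\tau^2$. Keep only the triples starting with these neighbors. For every edge $xa$ of the original graph, the identity
$$\Gamma(x,a')-\Gamma(a,a')=\ell\Big(\frac{x-a'}{a-a'}\Big)+u_x-u_a$$
shows that $u_x-u_a$ is within $g$ of $\ell(F^\times)$. So each point $y$ of a remaining triple has some $t_y\in F^\times$ with $\|\ell(t_y)-u_y+u_{a^*}\|\le2g$.

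Put $\tilde y=t_y(y,1)\in F^2$. These vectors are pairwise independent, and $\ell(\det(\tilde y,\tilde z))$ is within $4g$ of $\Gamma(y,z)-2u_{a^*}$. By Cramer's rule, each remaining triple satisfies
\begin{equation}\label{eq:relation}
\tilde a'=p\tilde x+q\tilde a,\qquad\text{with $p,q$ small and nonzero.}
\end{equation}

Put $\sigma=\tau^2/8$. Repeatedly delete any point of $X$ or $A$ whose marginal mass is less than $\sigma/n$, together with its triples. This removes mass at most $3\sigma$. Say that a point $y$ is \emph{spanned} by a list of vectors if $\tilde y$ is a combination of them with small coefficients.

Suppose a nonempty set $N$ of remaining points of $A$ is spanned by a bounded list; we start with a single point. The triples with $a\in N$ have mass at least $\sigma|N|/n$, and each $x$ accounts for at most $|N|/n^2$ of it. So at least $\sigma n/2$ points $x$ each begin at least $\sigma|N|n^\beta/2$ of these triples. If for one such $x$ the third points $a'$ are all different, add $\tilde x$ to the list and replace $N$ by the set of these third points. This can happen at most $2/\beta$ times.

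In the end, each of these $x$ begins two triples $(x,a_1,a')$ and $(x,a_2,a')$ with $a_1\neq a_2$ in $N$. Subtract the two relations \eqref{eq:relation}. The coefficient of $\tilde x$ is nonzero, since $\tilde a_1,\tilde a_2$ are independent. Thus these $x$ are spanned, and all the triples that they begin have total mass at least $\sigma^2/2$.

If a point $a$ is the second entry of more than $n$ of the latter triples, then two of them share their third entry, and $a$ is spanned by the same argument. The other points $a$ account for mass at most $n^{-\beta}$. By symmetry, the triples consisting of three spanned points have mass at least $\sigma^2/3$.

Fix a small coefficient vector for each spanned point, and substitute it in \eqref{eq:relation}. This gives relations with small coefficients among the vectors in the list. If one of them is nontrivial, use it to shorten the list, and repeat. Eventually the coefficient vectors themselves satisfy \eqref{eq:relation}. They represent at most $2n$ distinct points of a complex projective space, in which our triples are collinear.

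Lines with fewer than $n^{\beta/2}$ points carry mass at most $n^{-\beta/2}$. By Theorem~\ref{thm:ST} and dyadic summation, lines with between $n^{\beta/2}$ and $cn$ points contain $O(n^{2-\beta/2}+cn^2)$ pairs. For a small constant $c$ they carry mass at most $\sigma^2/6$. There are $O(1)$ other lines, so one of them carries mass $\Omega(1)$. It contains $\Omega(n)$ points of each of $X$ and $A$.

Fix two points $y_1,y_2$ on this line. Any other point $y$ on it has $\tilde y=p\tilde y_1+q\tilde y_2$ with $p,q$ small and nonzero. Then
$$\frac qp=\frac{t_{y_1}(y_1-y)}{t_{y_2}(y-y_2)}$$
is the required M\"obius function of $y$.
\end{proof}

\section{Two special cases}\label{sec:special}

We work in the setting of Theorem~\ref{mainthm}, with all the data in a number field $F$. Let $(x,\ba)$ be a uniformly random point of the grid, and put $V=f(x,\ba)$. In the event that $x=a_j$ for some $j\in J$, which has probability $O(1/n)$, we instead let $V$ be the tuple $\ba$ itself.

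Fix $\beta,\tau\in(0,1)$. Call $j\in J$ \emph{recoverable} if the event
$$
\mathcal B_j=\{\PP(a_j\mid x,V)\le n^{-\beta}\}
$$
has probability less than $\tau$. Outside this event, $a_j$ belongs to a list of at most $n^\beta$ numbers determined by $(x,V)$. In this section $n$ is large, and implicit constants may depend on $k,m_j,\beta,\tau$.

\subsection{One set is much higher than the others}

\begin{prop}\label{prop:high}
There is a constant $C_0$ with the following property. Let $1\in J$ and $g\ge1$. Suppose that one of $X,A_1$ consists of numbers of height at least $C_0g$, and that the other sets among $X$ and $A_j$, $j\in J$, consist of numbers of height at most $g$. Then the index $1$ is recoverable.
\end{prop}

\begin{proof}
Assume that $\PP(\mathcal B_1)\ge\tau$. We define a random object $e$, with two \emph{ends} $u,u'$, two distinct high numbers $y,y'$, and some \emph{labels} $z_j$ of height at most $g$.

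If $X$ is high, let $e=(x,x',\ba)$ be uniform. Restrict to the event that $x\ne x'$ and that $\mathcal B_1$ holds for both $(x,\ba)$ and $(x',\ba)$. Put
$$(y,y')=(x,x'),\quad z_j=a_j\ (j\in J),\quad u=(x,x',f(x,\ba)),\quad u'=(x,x',f(x',\ba)).$$

If $A_1$ is high, let $e=(\ba,x,\ba')$, where $\ba'$ is a conditionally independent copy of $\ba$ given $(x,V)$. Restrict to the event that $a_1\ne a_1'$ and that $\mathcal B_1$ holds for both copies. There is now a single label:
$$(y,y')=(a_1,a_1'),\quad z_1=x,\quad u=(\ba,a_1'),\quad u'=(\ba',a_1).$$

In both cases the restricted measure $\pi$ has mass at least $\tau^2-o(1)$. Each end determines $(y,y')$ and takes at most $n^{k+2}$ values. Moreover, $\pi(u,z_1)\le n^{-\beta}P(u)$ for a probability distribution $P$, and likewise for $u'$. In the first case $P$ is the unrestricted law of $u$, and in the second it is uniform. Finally, there is a function $Y$ of an end, and a function $Y'$ of the other end, such that
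\begin{equation}\label{eq:ends}
\Big\|Y(u)-Y'(u')-\sum_jm_j\big(\delta(y,z_j)-\delta(y',z_j)\big)\Big\|=O(g).
\end{equation}
Indeed, take $Y=\ell(f(x,\ba))+\sum_jm_j\lambda(x)$ in the first case, and $Y=m_1\lambda(a_1)-\ell(W(\ba))$ in the second. Define $Y'$ symmetrically.

Repeatedly discard any value of $u$ whose remaining mass is less than $\tau^2P(u)/4$, and do the same for $u'$. Mass at least $\tau^2/3$ remains; normalize it. Now the atoms of $z_1$, given either end, are $O(n^{-\beta})$.

Put $L=\lceil(2k+5)/\beta\rceil$. Sample $e_1$, and obtain $e_2,\ldots,e_L$ by resampling, conditionally on $u'$ and on $u$ in turn. The pair $(y,y')$ never changes. The alternating sum $\Sigma$ of the functions $Y(u)-Y'(u')$ along the walk telescopes. Hence $(y,y',\Sigma)$ takes at most $n^{2k+4}$ values.

Put $h=\max(\|\lambda(y)\|,\|\lambda(y')\|)$. We describe the argument when $y$ attains the maximum; otherwise interchange $y$ and $y'$. Say that a function $Q\ge0$ \emph{captures} a number $z$ of height at most $g$ if
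$$\|\min(\delta(y,z),Q)\|\ge h/10.$$
If $Q$ captures $N$ numbers, then \eqref{eq:delta} gives $Nh/10\le\|Q\|+O(N^2g)$. So, for $C_0$ large, a function of norm $O(h)$ captures only $O(1)$ numbers.

Fix $t$, and let $z=z_1(e_t)$. Expand $\Sigma$ by \eqref{eq:ends}. Apart from $\pm m_1\delta(y,z)$, its terms fall into four groups: those from earlier times, those from later times, those from the other labels of $e_t$, and $\pm m_1\delta(y',z)$. For each group, the sum of absolute values captures $z$ with probability $o(1)$:
\begin{itemize}
\item For the first two groups, $z$ has atoms $O(n^{-\beta})$ given the past, and also given the future.
\item The third group occurs only when $X$ is high. Before the restriction, $a_1$ is independent of $x,x'$ and the other $a_j$.
\item If the fourth captures $z$, then so does $|m_1|(\delta(y,y')+\one_\infty)$, which depends only on $(y,y')$.
\end{itemize}
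When no group captures $z$, we have $\|\min(\delta(y,z),|\Sigma|)\|\ge0.6h-O(g)$, so $|\Sigma|$ captures $z$.

Thus, with probability $1-o(1)$, the sequence $(z_1(e_t))_{t\le L}$ lies in a fixed set of size $O(n^{2k+4})$. But each sequence has probability $O(n^{-\beta L})$, a contradiction.
\end{proof}

\subsection{A common bound on the heights}

\begin{prop}\label{prop:key}
There is $c>0$ such that the following holds for every $\gamma>0$ and all $n\ge n_0(\gamma)$. Suppose that $X$ and the $A_j$, $j\in J$, consist of numbers of height at most $h$, where $h\ge1$. If the index $1\in J$ is not recoverable, then there are $X'\subset X$ and $A'\subset A_1$, of size at least $cn$, with $\mathfrak h(X'\cup A')\le\gamma h$.
\end{prop}

\begin{proof}
Write $a=a_1$ and $A=A_1$, and put $\eta=\beta\tau/30$. Throughout the proof we divide all the weights $w_v$ by $h$. We keep a finite set of places, containing the archimedean ones, outside which all our numbers are integral and all their nonzero differences and the values of $W$ are units.

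We take $\eps_0$ small in terms of $\gamma$, then $\eps_1$ small in terms of $\eps_0$, and then $n$ large. Constants in $O(\cdot)$ and $\Omega(\cdot)$ do not depend on $\gamma,\eps_0,\eps_1$. All the norms that occur are bounded independently of $n$, so events of probability $o(1)$ can be ignored.

\paragraph{Step 1: Removing $W$.}
Run a Markov chain $\ba=\ba^0,\ba^1,\ldots$, independently of $x$. At each step, choose a fresh uniform point of $X$, and resample the state conditionally on this point and on the corresponding value of $V$. The uniform law is stationary. The numbers $H_t=H(\ba^t\mid\ba^0)$ lie in $[0,k\log n]$, so $H_{L+1}-H_L\le\eta\log n$ for some $L\le k/\eta$. Put $\bb=\ba^L$.

Let $\ba^{-1}$ be a conditionally independent copy of $\ba$ given $(x,V)$. Then
$$H(\bb\mid x,V)=H(\bb\mid x,V,\ba^{-1})\le H(\bb\mid\ba^{-1})=H_{L+1},$$
and so $I(\ba;\bb\mid x,V)\le\eta\log n$.

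The ratio $W(\ba)/W(\bb)$ is a product of $O(1)$ differences and their inverses. Hence
$$
\kappa=\frac1{m_1}\Big(\ell\big(W(\ba)/W(\bb)\big)-\sum_{j\in J}m_j\lambda(a_j)\Big)
$$
has norm $O(1)$. It is independent of $x$. By the definition of $f$, the triple $(x,V,\bb)$ determines the function
\begin{equation}\label{eq:Y}
Y=\delta(x,a)+\sum_{j\in J\setminus\{1\}}\frac{m_j}{m_1}\delta(x,a_j)+\kappa .
\end{equation}

\paragraph{Step 2: Recovering the large values of $\delta(x,a)$.}
Choose a positive function $s$, with $\|s\|=O(1)$, that dominates $\one_\infty$, $\EE|\kappa|$, and the average of $\delta$ over the pairs in each of the sets $X$ and $A_j$, $j\in J$. If $y$ is uniform in one of these sets, then
\begin{equation}\label{eq:tail}
\PP\big(\delta_v(y_0,y)>Ts_v\big)=O(T^{-1/2}+1/n)\qquad\text{for all $y_0\in F$, all $v$, and $T\ge1$}.
\end{equation}
Indeed, any two distinct such points $y$ have $\delta_v>(T-1)s_v$ by \eqref{eq:delta}, and Markov's inequality applies.

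For each $i=0,1$ we apply Lemma~\ref{lem:sparse} twice, with $K=2k$. Each time, $\omega$ consists of $(x,V,\bb)$ and all the side information obtained so far. First take $\xi=(\ba,\bb)$ and $\phi=\kappa$, with accuracy $\sigma_i=\eps_i\eta/(20K)$. The hypothesis on $N=Y-\kappa$ follows from \eqref{eq:tail}. We obtain $\hat\kappa$ such that $\kappa-\hat\kappa$ is the sum of a function bounded by a constant multiple of $s$ and an error of expected norm at most $\sigma_i$.

Next take $\xi=(x,a)$ and $\phi=\delta(x,a)$, with observation $Y-\hat\kappa$ and accuracy $\eps_i$. Now $N$ is the middle sum in \eqref{eq:Y} plus the bounded part of $\kappa-\hat\kappa$. We obtain $\hat\delta^i$, and $r_i\ge1$ depending only on $\eps_i$, with
\begin{equation}\label{eq:estimate}
\EE\big\|(|\delta(x,a)-\hat\delta^i|-r_is)^+\big\|\le\eps_i .
\end{equation}

Let $\Xi$ be the pointwise maximum of the absolute values of the terms in \eqref{eq:Y}. For any $R$ we have $\sum_{t\ge0}2^tRs\one_{\Xi>2^tRs}\le2\Xi$. So we can choose $R_0\ge(r_0/\eps_0)^2$, bounded in terms of $\eps_0$, with
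\begin{equation}\label{eq:R0}
\EE\|R_0s\one_{\Xi>R_0s}\|=O(\eps_0).
\end{equation}
Put $R_1=\max(2R_0,(r_1/\eps_1)^2)$. For $i=0,1$, split $\delta$ into
$$
D^i_v=K_{v,R_is_v}\qquad\text{and}\qquad S^i=\delta-D^i,
$$
where we set $S^i(y,y)=0$. By Lemma~\ref{lem:kernel}(i) we have $S^i\ge(\delta-R_is)^+$. By the same lemma and \eqref{eq:tail}, the difference of the two sides at $(x,a)$ has expected norm $O(\eps_i)$.

\paragraph{Step 3: Conditioning.}
By Lemma~\ref{lem:kernel}(i), we can write $D^i_v(y,z)=\langle\Phi^i_v(y),\Phi^i_v(z)\rangle$ in a Hilbert space. The weighted direct sum $\Phi^i$ over the places satisfies
$$\textstyle\langle\Phi^i(y),\Phi^i(z)\rangle=\int D^i(y,z),\qquad|\Phi^i(y)|^2=O(R_i).$$
Partition each of $X$ and $A$ into classes, called \emph{types}, and let $M^i(y)$ be the average of $\Phi^i$ over the type of $y$. We can arrange that, for $y\in\{x,a\}$, for $i=0,1$, and for every vector $q$ of length at most $1$ depending on the type of $y$,
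\begin{equation}\label{eq:types}
\EE|\langle\Phi^i(y)-M^i(y),q\rangle|\le\eps_1/\sqrt{R_1}.
\end{equation}
Indeed, if this fails, splitting each type by the sign of the inner product increases $\EE|M^i(y)|^2$ by at least $\eps_1^2/R_1$. So the number of types is bounded independently of $n$. In \eqref{eq:types}, $q$ may also depend on variables independent of $y$.

Let $\cF_0$ be generated by $x,V,\bb$, the four side variables of Step 2, and the type of $a$. By the chain rule, the variable $\log\big(\PP(a\mid\cF_0)/\PP(a\mid x,V)\big)$ has mean at most $(5\eta+o(1))\log n$. Its negative part has mean at most $1$. So it exceeds $\frac\beta2\log n$ with probability at most $\tau/2$. Since the index $1$ is not recoverable, the event $B_0=\{\PP(a\mid\cF_0)\le n^{-\beta/2}\}$ has probability at least $\tau/2$. Put
$$B=B_0\cap\{\PP(B_0\mid\cF_0)\ge\tau/4\},$$
and let $\cF$ be generated by $\cF_0$ and $B$. Then $\PP(B)\ge\tau/4$, and on $B$ the conditional atoms of $a$ given $\cF$ are at most $n^{-\beta/3}$.

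Let $a'$ be a conditionally independent copy of $a$ given $\cF$. For every fixed triple $(x_0,a_0,a_0')$,
\begin{equation}\label{eq:atoms}
\PP\big(B\text{ and }(x,a,a')=(x_0,a_0,a_0')\big)\le n^{-2-\beta/3}.
\end{equation}
Let $\cG$ be generated by $a,a'$, the type of $x$, and $B$. Let $x'$ be a conditionally independent copy of $x$ given $\cG$. The number of atoms of $\cG$ is at most $n^2$ times a constant independent of $n$. So \eqref{eq:atoms} gives $\PP(B,\ x=x')=o(1)$. This is where we use that $A$ is no larger than $X$.

Each of the pairs $(x,a),(x,a'),(x',a),(x',a')$ is uniform in $X\times A$. Outside an event of probability $o(1)$, the four points are distinct on $B$.

\paragraph{Step 4: The product formula.}
Put $\bar\Phi^i=\EE[\Phi^i(a)\mid\cF]$.

\begin{clm}\label{clm:main}
We have
\begin{align}
\EE\one_B\Big(|M^1(x)-M^1(a)|^2+|\bar\Phi^1-M^1(a)|^2\Big)&=O(\eps_1),\label{eq:equi}\\
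\EE\one_B\Big(\|S^0(x,a)-S^0(x,a')\|+\|S^0(x,a)-S^0(a,a')\|\Big)&=O(\sqrt{\eps_0}).\label{eq:sameS}
\end{align}
\end{clm}

\begin{proof}
Fix $i$ and omit the superscript. Since \eqref{eq:estimate} holds for both $a$ and $a'$, with the same $\hat\delta$, the tail bound \eqref{eq:tail} gives
\begin{equation}\label{eq:S1}
\EE\|S(x,a)-S(x,a')\|=O(\eps_i+r_iR_i^{-1/2})=O(\eps_i).
\end{equation}
The same holds with $x'$ in place of $x$. Now apply \eqref{eq:delta}. Its term $\one_\infty$ matters only where one of the four uniform pairs has $\delta>R_is$. So on $B$, up to errors of expected norm $O(\eps_i)$,
\begin{equation}\label{eq:S2}
S(a,a')\ge S_{\max}:=\max\big(S(x,a),S(x',a)\big),\qquad S(x,x')\ge\min\big(S(x,a),S(x',a)\big).
\end{equation}
Adding these, and using \eqref{eq:S1}, we get
$$
\EE\one_B\textstyle\int\big(S(a,a')+S(x,x')-S(x,a)-S(x',a')\big)\ge\EE\one_B\|S(a,a')-S_{\max}\|-O(\eps_i).
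$$
The corresponding expression for $D$ equals
$$
\EE\one_B\Big(|\bar\Phi|^2+\big|\EE[\Phi(x)\mid\cG]\big|^2-2\langle\Phi(x),\Phi(a)\rangle\Big).
$$
Expand the three terms around $M(a)$ and $M(x)$. The cross terms are $O(\eps_i)$ by \eqref{eq:types}. So this expression is at least
$$\EE\one_B\big(|M(x)-M(a)|^2+|\bar\Phi-M(a)|^2\big)-O(\eps_i).$$
The corresponding expression for $\delta=S+D$ is $o(1)$, by the first identity in \eqref{eq:delta}. Therefore
$$
\EE\one_B\Big(\|S(a,a')-S_{\max}\|+|M(x)-M(a)|^2+|\bar\Phi-M(a)|^2\Big)=O(\eps_i).
$$
For $i=1$ this gives \eqref{eq:equi}.

For $i=0$, put $p_v(t)=\PP(S_v(x,a)<t\mid\cG)$. Given $\cG$, the means of $(S(a,a')-S_{\max})^+_v$ and of $(S(a,a')-S(x,a))^+_v$ are the integrals of $p_v^2$ and of $p_v$, respectively, over $0<t<S_v(a,a')$. As $\|S(a,a')\|=O(1)$, Cauchy--Schwarz gives $\EE\one_B\|(S(a,a')-S(x,a))^+\|=O(\sqrt{\eps_0})$. Together with \eqref{eq:S1} and \eqref{eq:S2}, this proves \eqref{eq:sameS}.
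\end{proof}

\paragraph{Step 5: Equidistribution.}
Put $\rho=\eps_1^{1/3}$. By \eqref{eq:equi}, both distances appearing there are at most $\rho$ on a part $B_1\in\cF$ of $B$ with probability at least $\tau/5$. For a uniform $a^*\in A$, independent of everything else, we have $|M^1(x)-M^1(a^*)|\le\rho$ with conditional probability at least $\PP(B_1\mid x)$ given $x$. By Cauchy--Schwarz, there is therefore a fixed vector $M^*$ such that
$$B^*=B_1\cap\{|M^1(x)-M^*|\le\rho\}$$
has probability at least $\tau^2/25$. Note that $B^*\in\cF$. On $B^*$, the point $a$ lies in
$$A^*=\{y\in A\mid |M^1(y)-M^*|\le2\rho\}.$$
So $A^*$ is a union of types, of size $\Omega(n)$. Below, $z,z_1,\ldots,z_4$ are uniform in $A^*$ and independent of everything else.

A \emph{test function} is a function of the form
$$
\Psi(y)=\textstyle\int s\cdot P\big(D^0(y,y_1)/s,\ D^0(y,y_2)/s,\ D^0(y,y_3)/s\big),
$$
where $y_1,y_2,y_3\in X\cup A$, and $P=P_v$ is a polynomial whose degree and coefficients are bounded in terms of $\eps_0$.

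\begin{clm}\label{clm:replace}
Let $\Psi$ be a random test function, with $z$ independent of $\Psi$ and of all the earlier variables. Then $\EE\one_{B^*}(\Psi(y)-\Psi(z))=O(\eps_0)$ in each of the following cases:

(a) $y\in\{x,a\}$, and $\Psi$ is independent of $y$;

(b) $y\in\{a,a'\}$, and $\Psi$ is conditionally independent of $y$ given $\cF$.
\end{clm}

\begin{proof}
By Lemma~\ref{lem:kernel}(ii), the map $\Phi^1_v(y)/\sqrt{s_v}\mapsto(\Phi^0_v(y)/\sqrt{s_v})^{\otimes p}$ extends to a linear operator, of norm bounded in terms of $p$ and $R_0$. Apply its adjoint to each monomial of $P$. This shows that $\Psi(y)=\mathrm{const}+\langle\Phi^1(y),q\rangle$, with $|q|$ bounded in terms of $\eps_0$ alone. On $B^*$, the vectors $M^1(x)$, $M^1(a)$, $\bar\Phi^1$ and $\EE\Phi^1(z)$ are all within $3\rho$ of $M^*$. For $\eps_1$ small enough, (b) follows directly, and (a) follows from \eqref{eq:types}.
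\end{proof}

\paragraph{Step 6: The truncated part is trivial.}
Put
$$
\chi(y_1,y_2,y_3,y_4)=D^0(y_1,y_2)+D^0(y_3,y_4)-D^0(y_1,y_4)-D^0(y_3,y_2).
$$
This changes sign under $y_1\leftrightarrow y_3$, and under $y_2\leftrightarrow y_4$. By the Weierstrass theorem there is an odd polynomial $\psi$, of degree and coefficients bounded in terms of $\eps_0$, with $|\psi(t)|\le2$ and $t\psi(t)\ge|t|-\eps_0$ for $|t|\le2R_0$. Write $\chi^\sharp=\psi(\chi/s)$.

Let $\tilde Y$ be $Y$ clipped at $(k+1)R_0s$. It is $\cF$-measurable. By Claim~\ref{clm:replace}(b) we may replace $a$ by $z_2$ in the argument of $\chi^\sharp$ below, after which the mean vanishes by antisymmetry. Hence
$$
\EE\one_{B^*}\textstyle\int\tilde Y\,\chi^\sharp(x,a,z_3,z_4)=O(\eps_0).
$$
By \eqref{eq:R0}, up to an error of expected norm $O(\eps_0)$, the function $\tilde Y$ is the sum of $D^0(x,a)$ and of the other terms of \eqref{eq:Y}, each clipped at $R_0s$. Each of these other terms contributes $O(\eps_0)$, by Claim~\ref{clm:replace}(a) and antisymmetry: for $\delta(x,a_j)$ we replace $a$ by $z_2$, and for $\kappa$ we replace $x$ by $z_1$. In the term $D^0(x,a)$ we replace first $a$ and then $x$. Since $\PP(B^*)=\Omega(1)$, we conclude that
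$$
\EE\textstyle\int(\chi\chi^\sharp)(z_1,z_2,z_3,z_4)=4\,\EE\int D^0(z_1,z_2)\chi^\sharp(z_1,z_2,z_3,z_4)=O(\eps_0).
$$
By Claim~\ref{clm:replace}, replacing $a'$, $a$ and $x$ in this order, the same bound holds for $\EE\one_{B^*}\int\chi\chi^\sharp$ at any ordering of $x,a,a',z$. As $|\chi|\le\chi\chi^\sharp+\eps_0s$, we obtain
\begin{align}
\EE\|\chi(z_1,z_2,z_3,z_4)\|&=O(\eps_0),\label{eq:chi1}\\
\EE\one_{B^*}\big(\|\chi(x,a,z,a')\|+\|\chi(a,x,z,a')\|\big)&=O(\eps_0).\label{eq:chi2}
\end{align}

\begin{clm}\label{clm:large}
For every $h_0$, if $\eps_0$ is small enough in terms of $h_0$, then $h>h_0$.
\end{clm}

\begin{proof}
Suppose that $h\le h_0$. Then $s_v=O(h_0)$ on archimedean places of total weight at least $1/(2h_0)$. Fix such a place. By \eqref{eq:tail}, there is $T=T(h_0)$ such that every open chordal ball of radius $e^{-T}$ contains at most a quarter of $A^*$. Partition the sphere into $N=N(T)$ cells of diameter at most $e^{-T-5}$. The cells with at least $|A^*|/(2N)$ points of $A^*$ cover at least half of $A^*$. So two of them contain points at distance at least $e^{-T}$.

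With probability at least $(2N)^{-4}$, the points $z_1,z_2$ lie in the first of these cells and $z_3,z_4$ lie in the second. We may assume that $R_0\ge T+5$, and then $\chi_v\ge2(T+4)-2(T+1)=6$. This contradicts \eqref{eq:chi1} for small $\eps_0$.
\end{proof}

\paragraph{Step 7: Conclusion.}
Fix a value of $z$ for which \eqref{eq:chi2} holds, and put $u_y=\lambda(y)-D^0(y,z)$, extended by zero to the discarded places. In the notation of Lemma~\ref{lem:beck},
\begin{align*}
\Gamma(x,a)-\Gamma(x,a')&=S^0(x,a)-S^0(x,a')+\chi(x,a,z,a'),\\
\Gamma(x,a)-\Gamma(a,a')&=S^0(x,a)-S^0(a,a')+\chi(a,x,z,a').
\end{align*}
Restore the original weights. By \eqref{eq:sameS}, \eqref{eq:chi2} and Markov's inequality, on at least half of $B^*$ the points $x,a,a'$ are distinct and the three functions $\Gamma$ are within $g=1+O(\sqrt{\eps_0})h$ of one another. By \eqref{eq:atoms}, Lemma~\ref{lem:beck} applies to the law of $(x,a,a')$ restricted to this event. It gives sets $X',A'$ of size $\Omega(n)$ with
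$$\mathfrak h(X'\cup A')=O(1+\sqrt{\eps_0}\,h).$$
By Claim~\ref{clm:large}, this is at most $\gamma h$ when $\eps_0$ is small enough.
\end{proof}

\section{Proof of Theorem~\ref{mainthm}}\label{sec:main}

We first reduce to algebraic numbers. Consider the $\mathbb Q$-algebra generated by the given sets, the values of $W$, and the inverses of these values and of all nonzero differences of the given numbers. By the Nullstellensatz, it has a homomorphism to $\overline{\mathbb Q}$. This homomorphism is injective on the union of the sets, and it preserves equalities between values of $f$. So it suffices to treat its image.

Next, we may apply one M\"obius map to $X$ and to all the $A_j$, $j\in J$, provided it is finite on them. This multiplies $\prod(x-a_j)^{m_j}$ by a nonzero function of $x$, which is harmless, and by a nonzero function of $\ba$, which can be absorbed in $W$.

A \emph{subgrid} is a product of subsets of equal size, called its \emph{side}. Whenever we shrink some of the sets below, we shrink the others arbitrarily to match.

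\begin{lem}\label{lem:subgrid}
Fix $\beta,\tau$, and suppose that $J\ne\emptyset$ and that $n$ is large. Then some index of $J$ is recoverable on some subgrid of side $\Omega(n)$.
\end{lem}

\begin{proof}
Let $h$ be the minimum of $\mathfrak h(X'\cup\bigcup_{j\in J}A_j')$ over all subgrids of side $\lceil n/2\rceil$, and pass to a subgrid attaining it. Let $\gamma$ be a small constant. For each $j\in J$ in turn, apply Proposition~\ref{prop:key} to the current subgrid. Either $j$ is recoverable and we are done, or we pass to a smaller subgrid with $\mathfrak h(X'\cup A_j')\le\gamma h$.

Suppose the latter always happens. Choose a coordinate in which three points of the final set $X'$ are $0,1,2$, and discard the point at infinity if it occurs. By invariance of cross-ratios, the final sets $X'$ and $A_j'$, $j\in J$, consist of numbers of height at most some $g$ with $1\le g=O(\gamma h)$. For $\gamma$ small enough, $h-1\ge C_0g$.

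By minimality of $h$, one of the original sets $X$ and $A_j$, $j\in J$, has at least $n/2-2$ finite elements of height greater than $h-1$ in this coordinate. Form a subgrid from these elements and from the final subsets of the other sets. Proposition~\ref{prop:high} applies to it, after relabelling.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
We prove the following by induction on $|J|$. For all $\beta,\tau$ and large $n$, there are lists $\mathcal L(x,V)$, each of size at most $n^\beta$, such that $(a_j)_{j\in J}\in\mathcal L(x,V)$ with probability at least $1-\tau$. The case $J=\emptyset$ is trivial.

Apply Lemma~\ref{lem:subgrid} with $\beta/4$ and $\tau/4$. On the resulting subgrid, $(x,V)$ yields a list of candidates for some $a_j$. For each candidate, divide $V$ by $(x-a_j)^{m_j}$. Then apply the induction hypothesis on the same subgrid, with the same parameters and with $m_j$ replaced by $0$. This gives lists of size at most $n^{\beta/2}$, which fail on a proportion at most $\tau/2+o(1)$ of the subgrid. By averaging, we may assume that its side is exactly $\lfloor n/N\rfloor$, for an integer $N$ independent of $n$.

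Apart from $O(n^k)$ points, the grid can be partitioned into $N^{k+1}$ subgrids of this side, one of which is the subgrid just found. Repeat the argument in each of the others. After a bounded number of rounds, the subgrids that have received lists cover all but a proportion $\tau/4$ of the grid. Taking the union of their lists completes the induction.

Now take $\beta=\eps$, let $\tau$ tend to $0$ slowly, and delete the points at which the lists fail or some factor vanishes. This proves the first assertion. For some $x$, at least $n^k/2$ points $\ba$ remain. They have at least $n^{|J|}/2$ distinct projections, so $f(x,\cdot)$ takes at least $n^{|J|-\eps}/2$ values.
\end{proof}

\section{Products of differences and distinct $d$-volumes}\label{sec:app}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Number the vertices so that each one is either the first in its component or has an earlier neighbor. This changes $f$ at most by a sign. Delete the $O(n^{k-1})$ tuples with a repeated coordinate. Let $f_i$ be the product of those factors of $f$ that involve only $x_i,\ldots,x_k$. Then
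$$
\frac{f_i}{g_i(x_i)}=f_{i+1}(x_{i+1},\ldots,x_k)\prod_{j>i,\ ij\in E(G)}(x_i-x_j)^{m_{ij}}.
$$
For each $i<k$, apply Theorem~\ref{mainthm} with $\eps/k$ and $W=f_{i+1}$, setting $W=1$ on tuples with a repeated coordinate. In total this deletes $o(n^k)$ more tuples.

Fix a value of $f=f_1$, and fix the first coordinate of each component, in one of $n^c$ ways. For $i=1,\ldots,k-1$ in turn, $x_i$ and $f_i$ are already known. So there are at most $n^{\eps/k}$ choices for the coordinates at the later neighbors of $i$, and each choice determines $f_{i+1}$. Hence the value is taken by at most $n^{c+\eps}$ of the remaining tuples.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:app}]
Apart from at most one point, a projective image of the moment curve is parameterized by $(p_1(t),\ldots,p_d(t))/p_0(t)$, where $p_0,\ldots,p_d$ is a basis of the real polynomials of degree at most $d$. By the Vandermonde formula, the simplex with parameters $t_0,\ldots,t_d$ has volume equal to a fixed positive multiple of
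$$
\Big|\prod_{i=0}^dp_0(t_i)^{-1}\prod_{0\le i<j\le d}(t_i-t_j)\Big|.
$$
Theorem~\ref{thm:graph}, for the complete graph on $d+1$ vertices, gives $\Omega(n^{d-\eps})$ distinct volumes. On the moment curve itself $p_0=1$, so the volume depends only on the $d$ differences $t_i-t_0$. The parameters $1,\ldots,n$ therefore give $O(n^d)$ volumes.
\end{proof}

\end{document}
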